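\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PSL}{PSL_2(\mathbb{Z})}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\stated}[2]{\medskip\noindent{\bf #1}~~{\it #2}\medskip}

\begin{document}

\title{Equivariant Whitehead moves and soficity of Thompson's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thompson's groups $F$, $T$ and $V$ are shown to be sofic. The finite sets on which they approximately act are the sets of torsion-free subgroups of a given large index in the modular group, and the flip generating $T$ acts by an equivariant Whitehead move. The construction extends to all almost automorphisms of a regular tree whose singular set has Hausdorff dimension zero, and hence to R\"over's simple group. It also extends to the braided Thompson group and to asymptotic mapping class groups of Cantor surfaces. Finally, the sofic profile of $V$ is bounded above and below by exponentials of powers, so that it is finite but not polynomial.
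\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gr} introduced the class of groups whose multiplication can be imitated, with arbitrarily small error, by permutations of finite sets, and Weiss \cite{We} named them {\it sofic}. (The definition is recalled in Appendix A; see \cite{Pes} for a survey.) Sofic groups satisfy Gottschalk's surjunctivity conjecture \cite{Gr}, \cite{We} and Kaplansky's direct finiteness conjecture \cite{ES1}, and their von Neumann algebras are Connes embeddable \cite{ES2}.

Whether Thompson's groups $F<T<V$ \cite{CFP} are sofic is a long-standing question. Amenable groups are sofic, and so are their limits, which include the residually finite groups. However, a finitely presented limit of amenable groups is residually amenable. Since $T$ and $V$ are finitely presented, simple and non-amenable, they are not such limits, and $F$ is one only if it is amenable. Cornulier \cite{Co1} and Kar and Nikolov \cite{KN} found sofic groups which are not limits of amenable groups, using extensions and amalgams. Juschenko and Monod \cite{JM} found infinite finitely generated simple groups which are amenable, but these are not finitely presented.

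We prove that $F$, $T$ and $V$ are sofic. As far as we know, no infinite finitely presented simple group was previously known to be so. We then treat two larger families, which contain R\"over's group and the braided Thompson group respectively, and we estimate the size of the finite sets needed to approximate $V$.

The idea comes from the work of Penner and \v{S}ari\'c \cite{PS} on the punctured solenoid, and we next explain it for the group $T$.

Consider tessellations of the disk by ideal triangles with a distinguished oriented edge, or DOE. There are two basic moves: one performs a Whitehead move on the DOE, and the other advances the DOE to the next side of an adjacent triangle. They generate Penner's universal Ptolemy group \cite{Pe}, which is isomorphic to $T$ \cite{Im}, \cite{LS}. Penner and \v{S}ari\'c perform a Whitehead move on the Farey tessellation simultaneously along a whole orbit of a finite-index subgroup $K<\PSL$. The new tessellation is again combinatorially the Farey tessellation, and the identification conjugates $K$ onto another finite-index subgroup of $\PSL$ \cite[Lemmas 7.5 and 8.2]{PS}. These equivariant moves still obey the pentagon and commutativity relations.

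In \cite{PS}, the conjugating maps serve as generators for the modular group of the solenoid. Here we retain instead the assignment of the new subgroup to the old one. It preserves the index, so it acts on a finite set. A relation of $T$ holds at $K$ as soon as the polygon supporting it embeds in the quotient surface, and this happens for almost all $K$ of large index. The same surgery makes sense when the sides of the polygon are reattached in an arbitrary order, which leads from $T$ to $V$.

For even $n$, let $X_n$ be the set of torsion-free subgroups of index $3n$ in $\PSL$, and let $\dist$ be the normalized Hamming distance. The main result, stated here for $V$, is the following.

\stated{Theorem \ref{main}}{There are maps $\phi_n:V\to\Sym(X_n)$ such that $\dist(\phi_n(g)\phi_n(h),\phi_n(gh))=O(1/n)$ for all $g,h\in V$. For each $g\neq1$, the distance from $\phi_n(g)$ to the identity stays bounded away from zero as $n\to\infty$ through the multiples of a suitable integer.}

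\stated{Corollary \ref{thompson}}{Thompson's groups $F$, $T$, $V$ and all the Higman--Thompson groups $V_{d,r}$ are sofic.}

That large random trivalent graphs are locally trees is classical \cite{Bo}, and it was applied to subgroups of $\PSL$ by Brooks and Makover \cite{BM}. We need only a weak form of this fact. We prove it by deleting a root, as in the enumeration of maps \cite{WL}.

The group $V$ lies in Neretin's group of almost automorphisms of the trivalent tree. The {\it singular set} of an almost automorphism consists of the ends of the tree near which it does not agree with an element of $V$, and likewise for other valences. An element with non-empty singular set calls for infinitely many local surgeries. We stop these at a sparse random set of vertices.

\stated{Theorem \ref{thin}}{The almost automorphisms of a regular tree whose singular set has Hausdorff dimension zero form a sofic group.}

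This covers the R\"over--Nekrashevych groups \cite{Ro}, \cite{Ne} of all self-similar groups of subexponential activity. In particular it covers R\"over's finitely presented simple group, which contains Grigorchuk's infinite torsion group.

Thickening the tree gives a surface with a Cantor set of ends, assembled from a central piece $O$ and copies of a three-holed piece $P$. Its asymptotically rigid mapping classes form an extension $\B(O,P)$ of $V$ \cite{FK}, \cite{AF}, \cite{ABFPW}. Since $V$ is not amenable, the usual extension theorem for sofic groups does not apply. We thicken our finite graphs to closed surfaces instead.

\stated{Theorem \ref{amcg}}{The asymptotic mapping class groups $\B(O,P)$ are sofic. In particular, the universal mapping class group of genus zero and the braided Thompson group $BV$ are sofic.}

The sets $X_n$ are very large compared with the accuracy that they provide, and this cannot be avoided. Let $N(E,\epsilon)$ be the least size of a set on which a finite subset $E\subset V$ can be approximated to within $\epsilon$. Its growth is the {\it sofic profile} of Cornulier \cite{Co2}.

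\stated{Theorem \ref{profile}}{There are a finite set $E_0\subset V$ and $\kappa>0$ such that for every finite $E\supseteq E_0$ and all sufficiently small $\epsilon$,
$$\exp(\epsilon^{-\kappa})\leq N(E,\epsilon)\leq\exp(\epsilon^{-2}).$$}

Slofstra \cite{Sl} proved a lower bound of this form for another finitely presented group, which to our knowledge has not been shown to be sofic. Our lower bound follows his strategy.

Section 2 fixes notation for trees and their almost automorphisms. Section 3 introduces the finite sets and proves the counting estimate on which everything else rests. Section 4 constructs the approximate action and identifies it with equivariant Whitehead moves. Sections 5, 6 and 7 prove the last three theorems and are independent of one another. Section 8 collects some questions. Appendix A contains the criterion for soficity that we use, and should be read before Section 4. Appendix B states the results quoted in Sections 6 and 7.

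\section{Preliminaries}

Fix an integer $d\geq2$; Thompson's groups correspond to $d=2$. A {\it word} is a finite non-empty sequence whose first letter lies in $\{1,2\}$ and whose other letters lie in $\{1,\ldots,d\}$. Words are the vertices of the $(d+1)$-valent tree, in which $1$ is joined to $2$ and $w$ is joined to $w1,\ldots,wd$. We write $|w|$ for the number of letters of $w$. Prefixes are always non-empty, so $w$ has $|w|$ of them, counting itself.

Let $C$ be the Cantor set of infinite words, and let $C_w$ be the {\it cylinder} of those beginning with $w$. Two distinct points of $C$ are at distance $2^{-l}$ if they have exactly $l$ initial letters in common.

\begin{definition}
A {\it cut} is a finite set $A$ of words whose cylinders partition $C$. Its {\it interior} $A^\circ$ is the set of proper prefixes of words in $A$. We write $A\preceq B$ if $A^\circ\subseteq B^\circ$.
\end{definition}

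The map $A\mapsto A^\circ$ is a bijection from cuts to finite prefix-closed sets of words. A word lies in $A$ exactly when it is not in $A^\circ$ but all of its proper prefixes are. The words of length $l$ form a cut $A_l$, and $A_1\preceq A$ for every $A$. For $a\in A$, put
$$A^a=(A-\{a\})\cup\{a1,\ldots,ad\}.$$
If $A\preceq B$, then $B$ arises from $A$ by $|B^\circ-A^\circ|$ such splittings. In particular, $|A|=2+(d-1)|A^\circ|$.

Let $\mathcal W$ be the automorphism group of the rooted $d$-ary tree, acting on $\{1,\ldots,d\}^{\mathbb N}$.

\begin{definition}
Let $g$ be a homeomorphism of $C$. A word $w$ is {\it $g$-regular} if there are a word $g(w)$ and an element $g_w\in\mathcal W$ such that
$$g(w\xi)=g(w)\,g_w(\xi)\qquad\text{for all }\xi\in\{1,\ldots,d\}^{\mathbb N}.$$
It is {\it $g$-rigid} if moreover $g_w=1$. The homeomorphisms admitting a cut of regular words form {\it Neretin's group} $\N$ of almost automorphisms. Those admitting a cut of rigid words form the subgroup $\V$.
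\end{definition}

Regularity and rigidity pass from a word to its extensions. If $A$ is a cut of $g$-regular words, then $g(A)$ is a cut. If $w$ is $h$-regular, then $w$ is $gh$-regular if and only if $h(w)$ is $g$-regular, and in this case
\begin{equation}\label{cocycle}
(gh)(w)=g(h(w)),\qquad (gh)_w=g_{h(w)}\,h_w.
\end{equation}

The group $\V$ is the Higman--Thompson group $V_{d,2}$ \cite{Hi}, and for $d=2$ it is Thompson's group $V$. It contains $V_{d,r}$ as the subgroup supported on a union of $r$ disjoint cylinders. For every cut $A$, we regard $\Sym(A)$ as a subgroup of $\V$ by setting $\pi(a\xi)=\pi(a)\xi$.

The following is the familiar double commutator argument.

\begin{lemma}\label{normal}
Let $\V\leq G\leq\N$ and $1\neq g\in G$. There is a cut $A$ with $|A|\geq4$ such that the normal closure of $g$ in $G$ contains $\Alt(A)$.
\end{lemma}

\begin{proof}
Choose a cylinder $U$ disjoint from $g(U)$, and a cut $A$ with $|A|\geq4$ containing three words $a,b,c$ whose cylinders lie in $U$. Let $s=(a\,b)$ and $t=(b\,c)$. The element $u=sgs^{-1}g^{-1}$ lies in the normal closure. Since $gs^{-1}g^{-1}$ is supported in $g(U)$, it commutes with $t$, and so $utu^{-1}t^{-1}=sts^{-1}t^{-1}$. This is a three-cycle, and its conjugates under $\Sym(A)$ generate $\Alt(A)$.
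\end{proof}

\section{Fatgraphs with leaves}

A {\it fatgraph} is a finite graph, with loops and multiple edges allowed, together with a cyclic order on the half-edges at each vertex. Isomorphisms of fatgraphs are required to preserve the cyclic orders. A {\it leaf} is a vertex of valence one.

\begin{definition}
For a finite set $A$ and $m\geq0$, let $\Omega_m(A)$ be the set of fatgraphs such that
\begin{itemize}
\item the leaves are labelled bijectively by $A$;
\item there are $m$ other vertices, called {\it inner}, each of valence $d+1$;
\item every connected component contains a leaf.
\end{itemize}
They are taken up to isomorphism preserving the labels. We put $\Omega_m(A)=\emptyset$ for $m<0$.
\end{definition}

Notice that a component may consist of a single edge joining two leaves. A bijection $g:A\to A'$ induces a bijection $g_*:\Omega_m(A)\to\Omega_m(A')$ by relabelling.

An automorphism of a fatgraph which fixes a half-edge also fixes the opposite half-edge and the next one in the cyclic order. Hence {\it an automorphism fixing a leaf is the identity on the component of that leaf}. In particular, elements of $\Omega_m(A)$ have no non-trivial automorphisms preserving the labels, and we may speak without ambiguity of their vertices and edges.

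Let $A$ be a cut, $a\in A$ and $m\geq1$. Define the {\it merging map}
$$\mu:\Omega_{m-1}(A^a)\to\Omega_m(A)$$
as follows. Identify the leaves $a1,\ldots,ad$ to a single vertex, and join this vertex by a new edge to a new leaf labelled $a$. The cyclic order at the new vertex lists first the new edge and then the half-edges coming from $a1,\ldots,ad$.

\begin{lemma}\label{merge}
The map $\mu$ is injective, and the complement of its image has at most
$$\frac{|A|-1}{(d+1)m}\,|\Omega_m(A)|$$
elements.
\end{lemma}

\begin{proof}
Suppose that the leaf $a$ of $x\in\Omega_m(A)$ is adjacent to an inner vertex $v$. Delete this leaf and its edge, and separate the other $d$ half-edges at $v$ into leaves, labelled $a1,\ldots,ad$ in the cyclic order following the deleted edge. Each resulting component either is a component of $x$ or contains a new leaf. We thus obtain an element of $\Omega_{m-1}(A^a)$, and this operation is inverse to $\mu$.

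The complement of the image therefore consists of the graphs in which $a$ is joined by an edge to another leaf $b$. For fixed $b$, their number is $|\Omega_m(A-\{a,b\})|$.

Each $y\in\Omega_m(A-\{a,b\})$ has at least $(d+1)m$ oriented edges. Sever one of them, say $e$, at its midpoint, and label the new leaves on its initial and final halves by $a$ and $b$. The result lies in $\Omega_m(A)$. Rejoining $a$ to $b$ recovers the pair $(y,e)$, since $y$ has no non-trivial automorphisms. Hence
$$(d+1)m\,|\Omega_m(A-\{a,b\})|\leq|\Omega_m(A)|,$$
and it remains to sum over $b$.
\end{proof}

From now on, $n$ denotes a positive even integer. For a cut $A$, put
$$X_n(A)=\Omega_{n-|A^\circ|}(A),\qquad X_n=X_n(A_1).$$
The set $X_n$ is not empty: take a cycle of length $n$, replace every second edge by $d$ parallel edges, choose cyclic orders, and sever one edge. Cuts of equal cardinality have interiors of equal cardinality, so a bijection of cuts $g:A\to A'$ gives a bijection $g_*:X_n(A)\to X_n(A')$.

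For $A\preceq B$, composing merging maps gives an injection
$$\mu_{B,A}:X_n(B)\to X_n(A).$$
It attaches to the leaves a forest having one inner vertex $v(w)$ for each $w\in B^\circ-A^\circ$, and so it does not depend on the order of merging. If $w\in A\cap B^\circ$, then the leaf $w$ of $\mu_{B,A}(y)$ is adjacent to $v(w)$. We abbreviate $\mu_A=\mu_{A,A_1}$, so that $\mu_B=\mu_A\circ\mu_{B,A}$.

\begin{corollary}\label{count}
The image of $\mu_A:X_n(A)\to X_n$ contains all but a proportion at most $|A|^2/n$ of $X_n$.
\end{corollary}

\begin{proof}
We may assume $n\geq2|A|$. The map $\mu_A$ is a composition of $|A^\circ|<|A|$ merging maps. Each has $m\geq n/2$, and so omits a proportion at most $|A|/n$ of its target by Lemma \ref{merge}.
\end{proof}

\begin{lemma}\label{compatible}
Let $g\in\N$, and let $A\preceq B$ be cuts of $g$-regular words such that every word of $A-B$ is $g$-rigid. Then for all $y\in X_n(B)$,
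$$\mu_{g(B)}(g_*y)=\mu_{g(A)}\bigl(g_*\mu_{B,A}(y)\bigr).$$
\end{lemma}

\begin{proof}
Every word of $B^\circ-A^\circ$ has a prefix in $A-B$ and is therefore rigid. It thus suffices to treat $B=A^a$ with $a$ rigid. In this case $g(ai)=g(a)i$ for all $i$. Merging at $a$ and then relabelling is the same as relabelling and then merging at $g(a)$.
\end{proof}

The last lemma of this section will ensure that our approximate actions are faithful.

\begin{lemma}\label{nofix}
If $|A|\geq4$ and $|A|$ divides $n$, then no element of $X_n(A)$ is fixed by all of $\Alt(A)$.
\end{lemma}

\begin{proof}
Suppose that $y$ is fixed, so that each even permutation of its leaves is induced by an automorphism of the fatgraph. Given leaves $a\neq b$, some even permutation fixes $a$ and moves $b$. The corresponding automorphism is the identity on the component of $a$, which therefore does not contain $b$.

Thus $y$ has exactly $|A|$ components. They are isomorphic since $\Alt(A)$ is transitive, so $|A|$ divides the number $n-|A^\circ|$ of inner vertices. This is impossible because $0<|A^\circ|<|A|$.
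\end{proof}

\section{The approximate action of Thompson's groups}

For $g\in\V$, the words which are not $g$-rigid form a finite prefix-closed set. It is the interior of a cut $A(g)$, and $A(g)\preceq A$ for every cut $A$ of $g$-rigid words.

\begin{definition}
Let $\phi_n(g)$ be the partial injection of $X_n$ given by
\begin{equation}\label{action}
\phi_n(g)\bigl(\mu_A(y)\bigr)=\mu_{g(A)}(g_*y),\qquad y\in X_n(A),
\end{equation}
where $A=A(g)$.
\end{definition}

By Lemma \ref{compatible}, formula (\ref{action}) then holds for every cut $A$ of $g$-rigid words.

Before using this definition, we relate it to \cite{PS}. Let $d=2$. Joining the two leaves of $x\in X_n$ produces a connected trivalent fatgraph with $n$ vertices and a distinguished oriented edge. Its dual is an ideal triangulation of a punctured surface by $n$ triangles with a DOE. The universal cover of the latter is the Farey tessellation $\tau_*$, on whose oriented edges $\PSL$ acts simply transitively. Requiring the standard DOE of $\tau_*$ to cover the given one, we identify $X_n$ with the set of torsion-free subgroups $K<\PSL$ of index $3n$.

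The group $T$ is generated by the cyclic permutations $\alpha=(11\ \,12\ \,21\ \,22)$ and $\beta=(1\ \,21\ \,22)$; see \cite{LS}.

\begin{proposition}
The map $\phi_n(\beta)$ keeps the triangulation and advances the DOE around a triangle. The map $\phi_n(\alpha)$ is defined when the DOE borders two distinct triangles, and it performs the Whitehead move along the DOE. Equivalently, it sends $K$ to $h^{-1}Kh$, where $h$ is the characteristic map carrying $\tau_*$ to the tessellation with DOE produced by the $K$-equivariant Whitehead move.
\end{proposition}

\begin{proof}
For $A=\{1,21,22\}$, the closed fatgraph associated with $\mu_A(y)$ arises by identifying the three leaves of $y$ to one vertex, in this cyclic order. A cyclic relabelling changes only which edge at that vertex is distinguished.

For $A=A_2$, the closed fatgraph arises by identifying $11$ with $12$ and $21$ with $22$, and joining the two new vertices by the distinguished edge. The four half-edges occur around that edge in the cyclic order $11,12,21,22$. Relabelling by $\alpha$ preserves this cyclic order and pairs neighbours in the other way. This is dual to the Whitehead move, and $\alpha$ and $\alpha^{-1}$ give the two orientations of the new edge.

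The move lifts to the $K$-equivariant move on $\tau_*$. The map $h^{-1}$ identifies the resulting tessellation and DOE with the standard ones, so it conjugates $K$ to the new subgroup, as in \cite[Lemma 7.5]{PS}.
\end{proof}

We return to arbitrary $d$, and extend each $\phi_n(g)$ in any manner to a permutation of $X_n$.

\begin{theorem}\label{main}
The maps $\phi_n:\V\to\Sym(X_n)$ have the following properties.

{\rm (i)} For all $g,h\in\V$, we have $\dist(\phi_n(g)\phi_n(h),\phi_n(gh))=O(1/n)$.

{\rm (ii)} For each $g\neq1$, there is an even integer $k$ such that $\liminf\dist(\phi_n(g),1)>0$ as $n\to\infty$ through the multiples of $k$.
\end{theorem}

\begin{proof}
Let $A$ be a cut of words which are both $h$-rigid and $gh$-rigid. By (\ref{cocycle}), the words of $h(A)$ are $g$-rigid. For $y\in X_n(A)$, formula (\ref{action}) gives
$$\phi_n(g)\phi_n(h)\,\mu_A(y)=\phi_n(g)\,\mu_{h(A)}(h_*y)=\mu_{gh(A)}(g_*h_*y)=\phi_n(gh)\,\mu_A(y).$$
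By Corollary \ref{count}, the distance in (i) is at most $|A|^2/n$.

For (ii), take the cut $A$ associated with $g$ in Lemma \ref{normal}, and let $k=2|A|$. Suppose that $\dist(\phi_n(g),1)\to0$ along a sequence of multiples of $k$ tending to infinity. By (i), this sequence defines an approximate action in the sense of Appendix A. Its kernel is a normal subgroup containing $g$, and hence contains $\Alt(A)$.

Since $\Alt(A)$ is finite, Corollary \ref{count} shows that for some $n$ in the sequence, some point $\mu_A(y)$ is fixed by $\phi_n(\pi)$ for every $\pi\in\Alt(A)$. By (\ref{action}) and the injectivity of $\mu_A$, we get $\pi_*y=y$ for all these $\pi$. This contradicts Lemma \ref{nofix}.
\end{proof}

\begin{corollary}\label{thompson}
Thompson's groups $F$, $T$, $V$ and all the Higman--Thompson groups $V_{d,r}$ are sofic.
\end{corollary}

\begin{proof}
Along the sequence $n=i!$, $i\geq2$, the maps $\phi_n$ form an approximate action with trivial kernel. Thus $\V$ is sofic by Lemma A.1, and so are its subgroups.
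\end{proof}

\section{Almost automorphisms with thin singular set}

\begin{definition}
The {\it singular set} $\Sing(g)$ of $g\in\N$ is the closed set of points of $C$ having no $g$-rigid prefix. Let $\N_0$ be the set of $g\in\N$ for which $\Sing(g)$ is empty or has Hausdorff dimension zero.
\end{definition}

Elements of $\N$ are bi-Lipschitz, and (\ref{cocycle}) gives
$$\Sing(gh)\subseteq\Sing(h)\cup h^{-1}\Sing(g),\qquad\Sing(g^{-1})=g\Sing(g).$$
Thus $\N_0$ is a group containing $\V$. We consider it without any topology.

Fix $n$ and an integer $0\leq s\leq n$. Let $Z(A)$ be the set of elements of $X_n(A)$ equipped with a set of exactly $s$ {\it marked} inner vertices, and put $Z=Z_{n,s}=Z(A_1)$. Merging and relabelling carry the marks along, and the vertices created by merging are left unmarked. This defines injections $\mu_{B,A}:Z(B)\to Z(A)$ and bijections $g_*$, for which Lemma \ref{compatible} holds with the same proof.

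\begin{definition}
A word $a\in A$ is {\it blocked} in $y\in Z(A)$ if the leaf $a$ is adjacent to a marked vertex. The pair $(A,y)$ is a {\it witness} for $g\in\N$ at the point $\mu_A(y)\in Z$ if every word of $A$ is $g$-regular, and every word of $A$ which is not blocked is $g$-rigid. In this case, we set
$$\phi(g)\bigl(\mu_A(y)\bigr)=\mu_{g(A)}(g_*y).$$
\end{definition}

\begin{lemma}\label{witness}
The map $\phi(g)$ is a well-defined partial injection of $Z$. If $h$ and $gh$ have a common witness at $z$, then $\phi(g)\phi(h)z$ is defined and equals $\phi(gh)z$.
\end{lemma}

\begin{proof}
Let $(A,y)$ and $(B,y')$ be witnesses for $g$ at the same point, and let $D$ be the cut with interior $A^\circ\cap B^\circ$. Each word of $D$ lies in $A$ or in $B$, and so is $g$-regular. Since $\mu_D$ is injective, we have $\mu_{A,D}(y)=\mu_{B,D}(y')$; call this element $y''$.

A word $w\in D-A$ lies in both $A^\circ$ and $B$. Its leaf in $y''$ is adjacent to the unmarked vertex $v(w)$ created by $\mu_{A,D}$. Were $w$ blocked in $y'$, it would remain blocked in $\mu_{B,D}(y')=y''$. Hence $w$ is not blocked in $y'$, and so it is $g$-rigid. Lemma \ref{compatible} now gives $\mu_{g(A)}(g_*y)=\mu_{g(D)}(g_*y'')$. By symmetry, the same value results from $(B,y')$. Thus $\phi(g)$ is well defined.

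If $(A,y)$ is a witness for $g$ at $z$, then $(g(A),g_*y)$ is a witness for $g^{-1}$ at $\phi(g)z$, and it gives the value $z$. Thus $\phi(g)$ is injective.

Finally, let $(A,y)$ be a witness for $h$ and $gh$ at $z$. By (\ref{cocycle}), the pair $(h(A),h_*y)$ is a witness for $g$ at $\phi(h)z$. It gives the value $\mu_{gh(A)}(g_*h_*y)=\phi(gh)z$.
\end{proof}

We next show that witnesses usually exist. This is the easy direction of Lyons' relation between percolation on a tree and the dimension of its boundary \cite{Ly}.

\begin{lemma}\label{percolation}
Let $E\subset\N_0$ be finite and $\epsilon>0$. For every sufficiently large integer $q$, the following holds for all sufficiently large even multiples $n$ of $q$. Outside a subset of proportion at most $\epsilon$, each point of $Z_{n,n/q}$ has a witness common to all the elements of $E$.
\end{lemma}

\begin{proof}
Choose $l$ so that the words of length $l$ are $g$-regular for all $g\in E$. Let $q\geq2$ satisfy $|A_l^\circ|/q<\epsilon/3$. The union of the singular sets of the elements of $E$ is compact and has dimension zero. It is therefore covered by the cylinders of a finite set $U$ of words with
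$$\sum_{u\in U}(1-1/q)^{|u|}<\epsilon/3.$$
The complement of these cylinders is compact. We may thus choose $l'$, larger than $l$ and than every $|u|$, so that each word of length $l'$ with no prefix in $U$ is $g$-rigid for all $g\in E$. Put $B=A_{l'}$, and let $n$ satisfy $|B|^2/n<\epsilon/3$.

A uniformly random $z\in Z_{n,n/q}$ consists of a uniformly random $x\in X_n$ and a uniformly random set of $n/q$ of its $n$ inner vertices. Any given vertex is marked with probability $1/q$. Any $j$ given vertices are all unmarked with probability at most $(1-1/q)^j$. If $x=\mu_B(x')$, then the vertices $v(w)$ with $|w|<l'$ are distinct, and we call the word $w$ marked when $v(w)$ is. By Corollary \ref{count} and our choices, the following three conditions hold simultaneously with probability at least $1-\epsilon$:
\begin{itemize}
\item[(a)] $x=\mu_B(x')$ for some $x'\in X_n(B)$;
\item[(b)] no word of length less than $l$ is marked;
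\item[(c)] every $u\in U$ has a marked prefix.
\end{itemize}

Assume these conditions. Let $A\preceq B$ be the cut whose interior consists of the words of length less than $l'$ having no marked prefix. All the marked vertices belong to $\mu_{B,A}(x')$, so they define an element $y\in Z(A)$ with $\mu_A(y)=z$.

By (b), each $a\in A$ has length at least $l$, and so is regular for every element of $E$. If $|a|<l'$, then $a$ is marked, and hence blocked in $y$. If $|a|=l'$, then no proper prefix of $a$ is marked, so by (c) it has no prefix in $U$. It is then rigid for every element of $E$. Thus $(A,y)$ is the required witness.
\end{proof}

\begin{theorem}\label{thin}
The group $\N_0$ is sofic.
\end{theorem}

\begin{proof}
It suffices to treat a countable subgroup $G$ containing $\V$. Let $E_1\subseteq E_2\subseteq\cdots$ be finite sets exhausting $G$. Apply Lemma \ref{percolation} to $E_i$ and $\epsilon=1/i$, choosing $q_i\geq i$ and $n_i$ divisible by $i!$. By Lemma \ref{witness}, the resulting partial injections form an approximate action of $G$ on the sets $Z_i=Z_{n_i,n_i/q_i}$.

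If its kernel were non-trivial, it would contain $\Alt(A)$ for some cut $A$ with $|A|\geq4$, by Lemma \ref{normal}. The image of $\mu_A$ omits a proportion at most $|A|^2/n_i+|A^\circ|/q_i$ of $Z_i$, which tends to zero. On this image, $\pi\in\Alt(A)$ acts by $\mu_A(y)\mapsto\mu_A(\pi_*y)$. Hence for some $i\geq|A|$, some $y$ would be fixed by all of $\Alt(A)$. Forgetting the marks, we contradict Lemma \ref{nofix}. The kernel is therefore trivial, and Lemma A.1 applies.
\end{proof}

The {\it section} of $h\in\mathcal W$ at a vertex $v$ is the element $h_v\in\mathcal W$ with $h(v\xi)=h(v)h_v(\xi)$. A subgroup $H\leq\mathcal W$ is {\it self-similar} if it contains all the sections of its elements. It has {\it subexponential activity} if for each $h\in H$, the number of vertices at level $l$ with non-trivial section is $e^{o(l)}$. This includes the groups of bounded and polynomial automata of Sidki \cite{Si}.

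The {\it R\"over--Nekrashevych group} $V_d(H)$ consists of the homeomorphisms of $\{1,\ldots,d\}^{\mathbb N}$ which have the form $v\xi\mapsto v'h(\xi)$, with $h\in H$, on each member of some finite partition into cylinders \cite{Ne}.

\begin{corollary}
If $H$ is self-similar of subexponential activity, then $V_d(H)$ is sofic. In particular, R\"over's group is sofic.
\end{corollary}

\begin{proof}
Let $V_d(H)$ act on $C_1$ and fix $C_2$ pointwise. The singular set of each element is covered by $e^{o(l)}$ cylinders of diameter $2^{-l}$, so $V_d(H)\leq\N_0$. R\"over's group \cite{Ro} is $V_2(H)$ for the first Grigorchuk group $H$, whose activity is bounded.
\end{proof}

\section{Asymptotic mapping class groups}

In this section $d=2$. Surfaces are oriented and homeomorphisms preserve orientation. Each boundary circle is parametrized by $\mathbb R/\mathbb Z$ compatibly with its orientation, and two circles are always glued by $\theta\mapsto-\theta$.

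Let $O$ be a compact connected surface with two boundary circles, labelled $1,2$. Let $P$ be a compact connected surface with three boundary circles $\partial_0,\partial_1,\partial_2$. We fix a homeomorphism $\rho$ of $P$ of order three which carries $\partial_j$ to $\partial_{j+1}$, with indices modulo three, and respects the parametrizations. A pair of pants and a three-holed torus are examples.

For each cut $A$, define a surface $S_A$ with boundary circles labelled by $A$, as follows. Put $S_{A_1}=O$. To obtain $S_{A^a}$, glue a copy of $P$ along $\partial_0$ to the circle $a$ of $S_A$, and label $\partial_1,\partial_2$ by $a1,a2$.

An {\it admissible map} is a homeomorphism $f:S_A\to S_B$ which respects the boundary parametrizations, taken up to isotopy relative to the boundary. It induces a bijection $A\to B$. It has an {\it extension} $S_{A^a}\to S_{B^{f(a)}}$ given by the identity of $P$ on the new piece, and we use the same term for iterated extensions.

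\begin{definition}
The {\it asymptotic mapping class group} $\B(O,P)$ consists of the admissible maps, two being identified if they have a common extension. Elements are multiplied by composing suitable extensions.
\end{definition}

This is the usual group of asymptotically rigid mapping classes of $\bigcup_AS_A$. It is countable, and the induced bijections of cuts define a homomorphism $g\mapsto\bar g$ onto $V$.

If $O$ is an annulus and $P$ is a pair of pants, we obtain the universal mapping class group of genus zero of Funar and Kapoudjian \cite{FK}. As shown there, it contains the braided Thompson group $BV$ of Brin \cite{Br} and Dehornoy \cite{De}. Giving $O$ positive genus yields the groups of \cite{AF}, and giving $P$ genus one yields the infinite genus group considered in \cite{ABFPW}.

\begin{theorem}\label{amcg}
The groups $\B(O,P)$ are sofic. In particular, the universal mapping class group of genus zero and the braided Thompson group $BV$ are sofic.
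\end{theorem}

\begin{proof}
We first thicken each $x\in X_n$ to a closed surface $S(x)$. Take a copy $P_v$ of $P$ for each inner vertex $v$, with boundary circles corresponding in cyclic order to the half-edges at $v$. More precisely, each half-edge at $v$ determines an identification of $P_v$ with $P$ taking its circle to $\partial_0$, and the three identifications differ by powers of $\rho$. Let the two circles of $O$ correspond to the two leaves, and glue circles in pairs according to the edges of $x$.

The surface $S(x)$ is connected and has Euler characteristic $\chi(O)+n\chi(P)$. It is therefore homeomorphic to a surface $\Sigma_n$ independent of $x$.

If $x=\mu_A(y)$, then $S(x)$ is obtained from $S_A$ and the pieces at the inner vertices of $y$ by gluing according to the edges of $y$. Let $f:S_A\to S_B$ represent $g\in\B(O,P)$, and put $x'=\mu_B(\bar g_*y)=\phi_n(\bar g)x$. Using $f$ on $S_A$ and the identity on the other pieces, we get an isotopy class of homeomorphisms
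$$f_x:S(x)\to S(x').$$
For composable admissible maps, we have $(f'f)_x=f'_{x'}f_x$. Moreover, if $x$ lies in the image of $\mu_{A'}$ with $A\preceq A'$, then $f$ and its extension to $S_{A'}$ give the same class $f_x$.

Let $Y_n$ be the set of pairs $(x,m)$, where $x\in X_n$ and $m$ is an isotopy class of homeomorphisms $S(x)\to\Sigma_n$. The group $\Mod(\Sigma_n)$ acts by post-composition, simply transitively on each fibre of $Y_n\to X_n$.

Choose once and for all a representative $f^g$ of each $g$, defined on some $S_A$ with $|A|\geq3$. For $x$ in the image of this $\mu_A$, set
$$\psi_n(g)(x,m)=\bigl(\phi_n(\bar g)x,\ m\circ(f^g_x)^{-1}\bigr).$$
This partial injection commutes with $\Mod(\Sigma_n)$. Given $g$ and $h$, there is a cut $A$ such that suitable extensions satisfy $f^gf^h=f^{gh}$ on $S_A$. It follows that $\psi_n(g)\psi_n(h)=\psi_n(gh)$ over the image of $\mu_A$.

Let $n=i!$, and let $L_n$ be any normal subgroup of finite index in $\Mod(\Sigma_n)$. The set $L_n\backslash Y_n$ is finite, and its fibres over $X_n$ all have the same size. By Corollary \ref{count}, the $\psi_n$ descend to an approximate action on these sets. By Theorem \ref{main}(ii), its kernel contains no $g$ with $\bar g\neq1$. It remains to choose $L_n$ so as to exclude the other non-trivial elements.

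Suppose that $g\neq1$ and $\bar g=1$. Then $f=f^g$ is a non-trivial element of $\Mod(S_A)$, and $\chi(S_A)<0$. Let $A'$ be obtained by splitting every word of $A$, and let $x=\mu_A(y)$ lie in the image of $\mu_{A'}$. Each leaf of $y$ is then adjacent to an inner vertex. Thus $S_A$ is embedded in $S(x)$, and each complementary component is a union of copies of $P$. By Theorem B.1, we have $f_x\neq1$.

Now $\psi_n(g)$ fixes the class of $(x,m)$ only if $mf_xm^{-1}\in L_n$. As $m$ varies, these elements form one non-trivial conjugacy class of $\Mod(\Sigma_n)$. Enumerate the elements $g\neq1$ with $\bar g=1$. For $n=i!$, the first $i$ of them and the finitely many relevant $x\in X_n$ give finitely many such classes. By Theorem B.2, we may choose $L_n$ to miss them all.

With this choice, each such $g$ fixes a proportion of points tending to zero, by Corollary \ref{count} applied to $A'$. The kernel is trivial, and Lemma A.1 applies.
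\end{proof}

\section{The sofic profile of $V$}

We keep $d=2$. Recall that $N(E,\epsilon)$ is the least size of a set carrying an $(E,\epsilon)$-approximation of $V$, as defined in Appendix A. Following Slofstra \cite{Sl}, we bound it from below by finding large finite subgroups whose multiplication tables have short derivations from a fixed presentation. The next lemma uses the averaging argument behind the stability theorem of Gowers and Hatami \cite{GH}.

\begin{lemma}\label{finite}
Let $Q=\Sym(3)^k$, let $c_j$ be a three-cycle in the $j$th factor, and put $\delta=1/20$. Suppose that $\sigma:Q\to\Sym(Z)$ satisfies
$$\dist(\sigma(x)\sigma(y),\sigma(xy))\leq\delta,\qquad\dist(\sigma(c_j),1)\geq1-\delta$$
for all $x,y\in Q$ and all $j$. Then $|Z|\geq2^{k/3}/6$.
\end{lemma}

\begin{proof}
Put $N=|Z|$, and regard permutations as unitary operators on $\mathbb C^Z$, so that $\tr(u^{-1}v)=N(1-\dist(u,v))$. Write $\mathbb E$ for the average over $Q$. On $L^2(Q,\mathbb C^Z)$, taken with the uniform probability measure, let $(R(g)F)(x)=F(xg)$.

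The formula $(Jv)(x)=\sigma(x)v$ defines an isometry $J:\mathbb C^Z\to L^2(Q,\mathbb C^Z)$, and
$$J^*R(g)J=\mathbb E_x\,\sigma(x)^{-1}\sigma(xg).$$
Let $\Pi=JJ^*$ and $\bar\Pi=\mathbb E_g\,R(g)\Pi R(g)^{-1}$. Then $0\leq\bar\Pi\leq1$, the trace of $\bar\Pi$ is $N$, and $\bar\Pi$ commutes with $R$. The first hypothesis gives $\tr(\sigma(g)^{-1}J^*R(g)J)\geq(1-\delta)N$. By the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm,
\begin{equation}\label{lower}
\tr(\bar\Pi\Pi)=\mathbb E_g\|J^*R(g)J\|_{HS}^2\geq(1-\delta)^2N\geq\tfrac9{10}N.
\end{equation}

The operator $\Theta_j=\frac13(2-R(c_j)-R(c_j)^{-1})$ is the central projection onto the part where the $j$th factor acts by copies of its two-dimensional irreducible representation. The two hypotheses give $\dist(\sigma(x),\sigma(xc_j))\geq1-2\delta$. Hence $\tr(R(c_j)^{\pm1}\Pi)\leq2\delta N$, and $\tr(\Theta_j\Pi)\geq\frac35N$.

Let $\Theta$ be the spectral projection of $\sum_j\Theta_j$ for the eigenvalues at least $k/3$. Since $k^{-1}\sum_j\Theta_j\leq\Theta+\frac13$, we get $\tr(\Theta\Pi)\geq\frac4{15}N$.

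Every irreducible subrepresentation in the range of $\Theta$ has dimension at least $2^{k/3}$. Each eigenvalue of $\bar\Pi$ on this range therefore has multiplicity at least $2^{k/3}$, and so is at most $2^{-k/3}N$. Thus $\bar\Pi\leq1-\Theta+2^{-k/3}N$, whence
$$\tr(\bar\Pi\Pi)\leq\tfrac{11}{15}N+2^{-k/3}N^2.$$
Comparison with (\ref{lower}) gives $2^{-k/3}N\geq1/6$.
\end{proof}

\begin{theorem}\label{profile}
There are a finite set $E_0\subset V$ and $\kappa>0$ such that for every finite $E\supseteq E_0$ and all sufficiently small $\epsilon$,
$$\exp(\epsilon^{-\kappa})\leq N(E,\epsilon)\leq\exp(\epsilon^{-2}).$$
\end{theorem}

\begin{proof}
We begin with the upper bound. By Theorem \ref{main}, there are an even integer $k$ and $\eta>0$ such that for all large multiples $n$ of $k$, every $g\in E-\{1\}$ moves a proportion at least $\eta$ of $X_n$. Consider the diagonal action on $X_n^r$. Its multiplicative errors on $E$ are $O(r/n)$, and each $g\in E-\{1\}$ fixes a proportion at most $(1-\eta)^r$.

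We thus obtain an $(E,\epsilon)$-approximation with $r=O(\log\epsilon^{-1})$ and $n=O(r/\epsilon)$. An element of $X_n$ is determined by a pairing of $3n+2$ half-edges, so
$$\log|X_n^r|=O(rn\log n)=O(\epsilon^{-1}\log^3\epsilon^{-1}).$$

For the lower bound, fix a finite presentation of $V$ whose generators include the three-cycle $c=(11\ \,12\ \,21)$. Let $E_0$ consist of the identity, the generators and their inverses, and the elements represented by initial segments of relators. Let $\phi:V\to\Sym(Z)$ be an $(E,\epsilon)$-approximation, and let $\psi$ be the homomorphism from the free group to $\Sym(Z)$ which agrees with $\phi$ on the generators.

Each relator is sent by $\psi$ to within $O(\epsilon)$ of the identity. Since $\dist$ is bi-invariant, a product of $t$ conjugates of relators and their inverses is sent to within $O(t\epsilon)$ of the identity. The constants depend only on the presentation.

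For $k\geq2$, choose a cut $A$ with $3k$ words and divide it into triples. This gives $Q=\Sym(3)^k\leq\Sym(A)$. Each $c_j$ is conjugate to $c$ by an element $u_j$ for which $A$ is rigid: send the $j$th triple to $11,12,21$, and send the other words to a partition of $C_{22}$ into $3k-3$ cylinders.

By Theorem B.3(i), the $u_j$ and all the elements of $Q$ are products of polynomially many generators and their inverses, as a function of $k$. Fix such expressions, and define $\sigma:Q\to\Sym(Z)$ by applying $\psi$ to them. Apply Theorem B.3(ii) to the multiplication table of $Q$ and to the relations $u_jc_ju_j^{-1}=c$. Since $\dist(\psi(c),1)>1-\epsilon$, we find a constant $b$, depending only on the presentation, such that both hypotheses of Lemma \ref{finite} hold whenever $k^b\epsilon\leq1/20$.

Taking $k=\lfloor(20\epsilon)^{-1/b}\rfloor$ gives the lower bound for any $\kappa<1/b$.
\end{proof}

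\section{Concluding Remarks and Questions}

Our construction does not bear on the amenability of $F$. The sets $X_n$ are not subsets of a Cayley graph, since the complement of the polygon being retriangulated closes up to a surface of finite type. It is this closing up which removes the boundary.

Is the whole of $\N$ sofic as an abstract group? Is $V_d(H)$ sofic for every contracting self-similar group $H$? In Section 5, the marks must be sparse enough to avoid a given cut and yet block every singular ray. Independent marks can do both only in dimension zero, so a different idea seems to be needed. We also do not know whether Brin's higher-dimensional groups $nV$, for $n\geq2$, or the group of all piecewise linear homeomorphisms of the circle can be treated by a similar surgery.

Finally, what is the correct exponent in Theorem \ref{profile}? Our proof shows that it is at most one. The lower bound uses finite subgroups of $V$ which have no counterpart in $F$ or $T$, and we do not know whether these two groups have polynomial sofic profile.

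\section*{Appendix A-Sofic groups}

For a non-empty finite set $Z$ and $u,v\in\Sym(Z)$, let $\dist(u,v)$ be the proportion of points at which $u$ and $v$ differ. This is a bi-invariant metric.

Given a finite subset $E$ of a group $G$ and $\epsilon>0$, an {\it $(E,\epsilon)$-approximation} is a map $\phi:G\to\Sym(Z)$ such that
$$\dist(\phi(g)\phi(h),\phi(gh))<\epsilon\quad(g,h\in E),\qquad\dist(\phi(g),1)>1-\epsilon\quad(g\in E-\{1\}).$$
The group is {\it sofic} if such maps exist for all $E$ and $\epsilon$. Subgroups of sofic groups are sofic, and a group is sofic if all of its finitely generated subgroups are.

An {\it approximate action} of $G$ consists of non-empty finite sets $Z_i$ and partial injections $\phi_i(g)$ of $Z_i$, for $g\in G$, with the following property. For all $g,h\in G$, the proportion of points at which $\phi_i(g)\phi_i(h)$ and $\phi_i(gh)$ are both defined and agree tends to one.

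In particular, the domain of each $\phi_i(g)$ has proportion tending to one. We extend $\phi_i(g)$ arbitrarily to a permutation. Fix a non-principal ultrafilter $\mathcal U$ on the indices, and put
$$\ell(g)=\lim_{\mathcal U}\dist(\phi_i(g),1).$$
This number does not depend on the extensions. The {\it kernel} of the approximate action is the set where $\ell$ vanishes. The following amplification argument is standard; see \cite{ES2}.

\stated{Lemma A.1}{The kernel of an approximate action of $G$ is a normal subgroup. If it is trivial, then $G$ is sofic.}

\begin{proof}
Taking $g=h=1$ shows that $\dist(\phi_i(1),1)\to0$, and then $\dist(\phi_i(g^{-1}),\phi_i(g)^{-1})\to0$ for every $g$. Bi-invariance now gives
$$\ell(gh)\leq\ell(g)+\ell(h),\qquad\ell(g^{-1})=\ell(g)=\ell(hgh^{-1}),$$
which proves the first assertion.

Suppose that the kernel is trivial. Given $E$ and $\epsilon$, choose $r$ with $(1-\ell(g))^r<\epsilon$ for all $g\in E-\{1\}$. On passing to the diagonal action on $Z_i^r$, proportions of fixed points are raised to the power $r$, while distances are multiplied by at most $r$. For a set of indices $i$ belonging to $\mathcal U$, this is an $(E,\epsilon)$-approximation.
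\end{proof}

\section*{Appendix B-Mapping class groups and word lengths}

For a compact oriented surface $S$, let $\Mod(S)$ be the group of orientation-preserving homeomorphisms fixing the boundary pointwise, up to isotopy relative to the boundary. The first two results are used only in Section 6.

\stated{Theorem B.1}{{\rm \cite[Theorem 3.18]{FM}} Let $S$ be a compact connected subsurface of a closed oriented surface $\Sigma$. If $S$ and every component of its complement have negative Euler characteristic, then extension by the identity defines an injection $\Mod(S)\to\Mod(\Sigma)$.}

\stated{Theorem B.2}{{\rm \cite{Gro}} The mapping class group of a closed oriented surface is residually finite.}

The last result is used only for the lower bound in Theorem \ref{profile}.

\stated{Theorem B.3}{Fix a finite presentation of $V$.

{\rm (i) \cite{Bi}} An element admitting a cut of $m$ rigid words has length $O(m\log m)$ in the generators.

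{\rm (ii) \cite{Gu}} The Dehn function of $V$ is bounded by a polynomial. That is, an element of length $l$ in the free group which is trivial in $V$ is a product of polynomially many, in $l$, conjugates of relators and their inverses.}

\end{document}
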